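\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\def\eps{\varepsilon}
\def\std{\mathrm{std}}
\def\E{\mathbb{E}}

\title{Subconvexity on $\GL_n$ does not follow from functional equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n \geq 100$. We construct Sato--Tate distributed Satake parameters
$A_p \in \SU(n)$ such that, for every nontrivial irreducible representation
$r$ and every primitive Dirichlet character $\chi$, the Euler product
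$L(s, r \otimes \chi)$ is entire and has the functional equation predicted
for a cusp form on $\GL_n(\mathbb{Z})$. All of the central values may be
prescribed in advance, subject to the evident symmetries and to a summability
condition at the level of the convexity bound. In particular, the standard
twists may have size $q^{n/4-o(1)}$ along a sequence of prime conductors $q$,
or they may all vanish. Thus the inputs from which Holowinsky and Nelson
derive subconvexity on $\GL_3$ yield no subconvex bound in large rank, even
when supplemented by the analytic properties of all Langlands $L$-functions.
The proof is a fixed point argument. It uses the recently established
zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the size of $L(\tfrac12, \pi \otimes \chi)$, in which
\begin{itemize}
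\item $\pi$ is a cusp form on $\GL_n(\mathbb{Z})$, held fixed, and
\item $\chi$ is a primitive Dirichlet character of large conductor $q$.
\end{itemize}
The subconvexity problem asks for some $\delta > 0$ with
\begin{equation}\label{eq:subconvex}
  L(\tfrac12, \pi \otimes \chi) \ll_\pi q^{n/4-\delta}.
\end{equation}
For $n=3$ and prime $q$, Munshi \cite{Mu} solved it with his $\GL_2$
$\delta$-method. Holowinsky and Nelson \cite{HN} then found a short proof,
valid for $\delta < 1/36$, that needs very little about $\pi$. It uses the
Hecke relations, a mean square bound for the coefficients, and the functional
equations of the Dirichlet twists, chiefly in the form of Voronoi summation.
Their argument has been extended to the $t$-aspect \cite{Lin}, to trace
functions \cite{KLMS} and to number fields \cite{Be}, and Sharma \cite{Sh} has
reached $\delta < 1/32$.

Holowinsky and Nelson ask how strong such methods really are, and for which
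problems they fail. One way to make this precise is to ask whether the listed
properties imply \eqref{eq:subconvex} in every rank. We show that they do not.
It does not help to grant the Ramanujan and Sato--Tate conjectures as well,
nor even the continuation and functional equation of every $L$-function that
Langlands \cite{La} attaches to $\pi$ and $\chi$.

To state the result, let $r$ be a nontrivial irreducible representation of
$\SU(n)$, of dimension $d = d_r$. Define integers $k_1,\dots,k_d$ by requiring
that $r(\diag(x^{n-1},x^{n-3},\dots,x^{1-n}))$ have eigenvalues $x^{k_j}$. Let
$\chi$ be a primitive character, possibly trivial, with conductor
$q = q_\chi$, parity $a \in \{0,1\}$ and root number
$\eps(\chi) = i^{-a} q^{-1/2} \sum_{x (q)} \chi(x) e^{2\pi i x/q}$. Given
$\kappa > 0$ and elements $A_p \in \SU(n)$ indexed by the primes, put
\[
  L(s, r \otimes \chi) := \prod_p \det\bigl(1 - \chi(p) r(A_p) p^{-s}\bigr)^{-1},
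  \qquad
  \gamma(s) := q^{ds/2} \prod_{j=1}^d \Gamma_{\mathbb{R}}(s + a + i \kappa k_j),
\]
where $\Re(s) > 1$ and $\Gamma_{\mathbb{R}}(s) = \pi^{-s/2}\Gamma(s/2)$. Set
$\Lambda(s, r \otimes \chi) := \gamma(s) L(s, r \otimes \chi)$. If the $A_p$
were the Satake parameters of a general cusp form on $\GL_n(\mathbb{Z})$ with
spectral parameters $i \kappa (n+1-2j)$, one would expect that
\begin{equation}\label{eq:nice}
  \begin{gathered}
  \Lambda(s, r \otimes \chi) \text{ is entire and bounded in vertical strips, and}\\
  \Lambda(s, r \otimes \chi) = \eps(\chi)^{d} \Lambda(1-s, \bar r \otimes \bar\chi).
  \end{gathered}
\end{equation}
The central values $z_{r,\chi} = L(\tfrac12, r \otimes \chi)$ would then satisfy
\begin{equation}\label{eq:sym}
  z_{r,\chi} = \eps(\chi)^{d}\, \overline{z_{r,\chi}},
  \qquad
  z_{\bar r,\bar\chi} = \overline{z_{r,\chi}}.
\end{equation}
Apart from a restriction on their size, they need satisfy nothing else.

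\begin{theorem}\label{thm:main}
Let $n \geq 100$. For each nontrivial irreducible representation $r$ of
$\SU(n)$ and each primitive Dirichlet character $\chi$, let
$z_{r,\chi} \in \mathbb{C}$ be given. Assume \eqref{eq:sym} and
\begin{equation}\label{eq:summable}
  \sum_{r,\chi} \frac{|z_{r,\chi}|}{q_\chi^{d_r/4}}
  \exp\bigl(d_r (\log q_\chi)^{19/20}\bigr) < \infty.
\end{equation}
Then for each sufficiently large $\kappa$ there is a sequence $(A_p)$,
equidistributed in $\SU(n)$ with respect to Haar measure, such that for all
$r$ and $\chi$ the assertions \eqref{eq:nice} hold and
\[
  L(\tfrac12, r \otimes \chi) = z_{r,\chi}.
\]
\end{theorem}

Write $\std$ for the standard representation.

\begin{corollary*}
Let $n \geq 100$. Each of the following holds for some $\kappa$ and some
equidistributed sequence $(A_p)$ that satisfies \eqref{eq:nice} for all $r$
and $\chi$.
\begin{enumerate}
\item[(i)] $|L(\tfrac12, \std \otimes \chi)| = q_\chi^{n/4 - o(1)}$ as $\chi$
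  runs through $\mathcal{X}$. Here $\mathcal{X}$ is any given infinite set of
  primitive characters having at most one member with
  $2^k \leq q_\chi < 2^{k+1}$ for each $k$. It may consist of Legendre
  symbols, for example.
\item[(ii)] $L(\tfrac12, r \otimes \chi) = 0$ for all $r$ and all $\chi$.
\end{enumerate}
\end{corollary*}

For (ii), take $z = 0$. For (i), take
\[
  z_{\std,\chi} = \eps(\chi)^{n/2} q^{n/4} \exp\bigl(-(n+1)(\log q)^{19/20}\bigr)
  \qquad (\chi \in \mathcal{X})
\]
with either choice of square root, take the conjugate values at the dual
indices, and take zero elsewhere.

Part (i) shows that the logarithmic saving in Soundararajan's weak
subconvexity bound \cite{So} cannot be raised to a power saving under these
hypotheses. Part (ii) bears on the problem of finding a nonvanishing twist,
solved for $n = 4$ by Radziwi{\l\l} and Yang \cite{RY}.

Theorem \ref{thm:main} is a negative result. It gives no new bound for any
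actual cusp form, and our sequences need not be automorphic (see Appendix
\ref{sec:comparison}). It places no obstacle before methods that use periods
on larger groups, such as those of Nelson \cite{Ne} and Hu--Nelson \cite{HuN}.
Its one deep input is the zero-free half-plane of the preprint \cite{OAI},
stated in \S\ref{sec:primes}.

The idea of the proof is to keep the Euler product exact and to solve for the
functional equation. We choose the $A_p$ at random and then move them
slightly, in a way that adds a function $c$ of our choice to each
$\log L(s, r\otimes\chi)$. The side effects $R$ of this move are smoother than
$c$: they continue to the left of $\Re(s) = 1$. We may therefore truncate
$e^R$, as in an approximate functional equation, and add its dual. This gives
a function that satisfies the functional equation exactly and is very close to
$e^R$ near $\Re(s) = 1$. The logarithm of the ratio is a new candidate for
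$c$, and we look for a fixed point.

The closest earlier results known to us give up either the Euler product or
the functional equation. Conrey and Ghosh \cite{CG} showed that the Lindel\"of
hypothesis can fail for a Dirichlet series with a functional equation but no
Euler product. Seip \cite{Se} and Bochkov--Romanov \cite{BR} prescribe the
zeros and poles of Euler products, without functional equation, by choosing
the coefficients at primes to follow a continuous model. Diamond, Montgomery
and Vorhauer \cite{DMV} use a random version of this device for Beurling
primes, and we borrow it. The principle that sparse conditions on a function
and its Fourier transform can be met by iteration appears in the work of
Kulikov, Nazarov and Sodin \cite{KNS}.

\section{Preliminaries}

\subsection{Asymptotic notation}
A quantity is \emph{fixed} if it depends at most on $n$ and on the sequence
$(A_p^0)$ chosen in \S\ref{sec:random}. It may not depend on $\kappa$, $r$,
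$\chi$, $s$, or on the unknown $c$ of \S\ref{sec:unknown}. The notation
$U \ll V$ means that $|U| \leq C V$ for some fixed $C$. Since the dimension
$d$ is unbounded, we also need a weaker relation:
\[
  U \prec V \quad \text{means that} \quad |U| \leq C^{d} V \text{ for some fixed } C.
\]
We assume throughout that $\kappa \geq 10$.

\subsection{General notation}
We write $s = \sigma + it$ and $f^*(s) := \overline{f(1-\bar s)}$. The symbol
$\int_{(v)}$ denotes the integral up the line of real part $v$. We abbreviate
$\iota = (r,\chi)$ and $\bar\iota = (\bar r,\bar\chi)$, and often omit the
subscript $\iota$. Put
\[
  \ell(q,t) := \log\bigl(10 q (1+|t|)\bigr), \quad
  E(q,t) := \exp\bigl(d\, \ell(q,t)^{19/20}\bigr), \quad
  Q(t) := q(\kappa + |t|).
\]
Since $\ell \geq 2$, we have
\begin{equation}\label{eq:ell}
  \ell(qq',t+t') \leq \ell(q,t) + \ell(q',t') \leq \ell(q,t)\ell(q',t').
\end{equation}
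For each fixed $\epsilon > 0$,
\begin{equation}\label{eq:E}
  E(q,t) \prec (q(1+|t|))^{\epsilon d},
  \qquad
  E(q,t) \prec \exp\bigl(d (\log q)^{19/20}\bigr) (1+|t|)^d.
\end{equation}

\subsection{Representations}\label{sec:reps}
We give $\SU(n)$ a bi-invariant metric and its Haar probability measure. Let
$\theta_r := \tr r$, and let $h_r$ be the norm of the highest weight of $r$
plus the half-sum of the positive roots. Each factor in Weyl's dimension
formula is at least $1$, and at least $n-1$ of them are $\gg h_r$. Hence
\begin{equation}\label{eq:h}
  h_r \ll d_r^{1/2}.
\end{equation}
In particular, the number of $r$ with $d_r \leq D$ is $\ll D^n$, and the
derivatives of $\theta_r$ of any fixed order $j$ are $\ll d_r^{j+1}$.

The $k_j$ are the weights of the restriction of $r$ to the principal $\SU(2)$,
so they are symmetric about $0$. Let $\nu = \nu_r$ be the number of $j$ with
$k_j > 0$. Then
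\begin{equation}\label{eq:nu}
  \nu \geq 50, \qquad d/(2n^2) \leq \nu \leq d/2.
\end{equation}
Indeed, the largest $k_j$ is at least $n-1$, so the restriction has a
constituent of dimension at least $n \geq 100$. Next, $2\nu$ is the rank of
the Lie algebra element $i\diag(n-1,\dots,1-n)$ acting in $r$. Some $n^2-1$
conjugates of this element span the Lie algebra. Their kernels intersect in
zero, so $2\nu(n^2-1) \geq d$.

\subsection{Gamma factors}
By the symmetry of the $k_j$, the function $\gamma$ is real on the real axis
and is the same for $\iota$ and $\bar\iota$. Put
\[
  X := \eps(\chi)^d \frac{\gamma^*}{\gamma}, \qquad
  G(s) := \prod_{j=1}^d \frac{s + i\kappa k_j}{s + 2 + i\kappa k_j}, \qquad
  B(s) := e^{d(s-1/2)^2} \frac{\gamma(1/2)}{\gamma(s)}.
\]
The functional equation in \eqref{eq:nice} reads $L = X L^*$. The role of $G$
is to make $\gamma G$ holomorphic for $\sigma > -1$. We have $|G| \leq 1$ for
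$\sigma \geq -1$ and $1/G \prec 1$ for $\sigma \geq 1/2$.

\begin{lemma}\label{lem:gamma}
We have
\begin{align}
  X(s) G^*(s) &\prec Q(t)^{-\nu(\sigma - 1/2)}
  && (\tfrac12 \leq \sigma \leq \tfrac32), \label{eq:X}\\
  |B(s)| + |B'(s)| &\prec q^{-d/4} \kappa^{-\nu/4} \log(q\kappa)\, e^{-dt^2/2}
  && (1 \leq \sigma \leq \tfrac32). \label{eq:B}
\end{align}
\end{lemma}
\begin{proof}
Stirling's formula gives
\[
  |\Gamma_{\mathbb{R}}(x+a+iy)| \asymp (1+|y|)^{(x+a-1)/2} e^{-\pi|y|/4}
  \qquad (\tfrac12 \leq x \leq 2).
\]
After multiplication by $(x+iy)/(x+2+iy)$, the upper bound holds for
$-\tfrac12 \leq x \leq 2$. Thus
\[
  X G^* \prec q^{d(1/2-\sigma)} \prod_j (1+|t+\kappa k_j|)^{1/2-\sigma}.
\]
At least $\nu$ indices $j$ have $|t + \kappa k_j| \geq \kappa + |t|$, and
\eqref{eq:X} follows.

Write $B(s) = Y^{1/2-s} B_0(s)$, where
$Y := q^{d/2} \prod_j (1+\kappa|k_j|)^{1/2}$. For $\tfrac12 \leq \sigma \leq 2$,
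Stirling's formula gives
\[
  B_0(s) \prec \bigl((1+|t|) e^{\pi|t|/4 - t^2}\bigr)^d \prec e^{-2dt^2/3}.
\]
We have $Y \geq q^{d/2}\kappa^{\nu/2}$, and $\log Y \prec \log(q\kappa)$
because $|k_j| < d$. Cauchy's estimate for $B_0'$ now gives \eqref{eq:B}.
\end{proof}

\subsection{Sums over primes}\label{sec:primes}
We use the following theorem of \cite{OAI}: \emph{no Dirichlet $L$-function,
including $\zeta$, has a zero in the half-plane $\sigma > 7/8$.} It enters
only through the next lemma.

\begin{lemma}\label{lem:primes}
Let $\xi$ be any Dirichlet character modulo $q$. Put $\delta_\xi = 1$ if $\xi$
is principal and $\delta_\xi = 0$ otherwise. For $\sigma > 1$, write
\[
  \sum_p \xi(p) p^{-s} = \delta_\xi \log \frac{s}{s-1} + P(s,\xi).
\]
Then $P(s,\xi)$ extends holomorphically to $\sigma > 7/8$, and
$P(s,\xi) \ll \ell(q,t)^{9/10}$ for $\sigma \geq 0.89$.
\end{lemma}
\begin{proof}
We follow Littlewood's argument (see \cite[\S14.2]{Ti}). Let $\xi_1$ be the
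primitive character inducing $\xi$. The function
$f(s) := \log\bigl((1-1/s)^{\delta_\xi} L(s,\xi_1)\bigr)$ is holomorphic for
$\sigma > 7/8$. It differs from $P(s,\xi)$ by the contribution of higher prime
powers and of the primes dividing $q$. That contribution is holomorphic for
$\sigma > 1/2$ and is $\ll \ell(q,t)^{1/2}$ for $\sigma \geq 7/8$.

Take $\epsilon = 1/400$. The real part of $f$ is at most a fixed multiple of
$\ell(q,t)$, so the Borel--Carath\'eodory theorem gives $f \ll \ell(q,t)$ for
$\sigma \geq 7/8 + \epsilon$. Also $f \ll 1$ for $\sigma \geq 1 + \epsilon$.
Between these two lines, the three-lines theorem for
$w \mapsto f(w) e^{(w-s)^2}$ gives $f(s) \ll \ell(q,t)^{8(1+\epsilon-\sigma)}$.
The exponent is at most $9/10$ when $\sigma \geq 0.89$.
\end{proof}

\section{Division of the proof}

\subsection{Moving the Satake parameters}
Consider real-valued class functions $\beta = \sum_r \beta_r \overline{\theta_r}$
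on $\SU(n)$, where $r$ runs over the nontrivial irreducible representations.
Put
\[
  |\beta|^2 := \sum_r 4^{d_r} |\beta_r|^2.
\]
By \S\ref{sec:reps}, this norm controls the $C^j$ norm for every fixed $j$.
Fix $\rho \in (0,1]$ such that $|\beta| \leq \rho$ implies
$\|\beta\|_\infty \leq 1/2$. Let $\Delta$ denote the Weyl denominator. By
Weyl's integration formula,
\begin{equation}\label{eq:Weyl}
  \int_{\SU(n)} |\Delta(A)|^{-2} \, dA < \infty.
\end{equation}

\begin{lemma}\label{lem:move}
For $|\beta| \leq \rho$ there are diffeomorphisms $\Psi_\beta$ of $\SU(n)$,
with $\Psi_0$ the identity, such that
\begin{equation}\label{eq:mean}
  \int \theta_r(\Psi_\beta A) \, dA = \beta_r,
  \qquad
  \operatorname{dist}(\Psi_\beta A, \Psi_{\tilde\beta} A) \ll |\beta - \tilde\beta|,
\end{equation}
and such that, for regular $A$,
\begin{equation}\label{eq:lip}
  \theta_r(\Psi_\beta A) \ll \frac{1}{|\Delta(A)|},
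  \qquad
  \theta_r(\Psi_\beta A) - \theta_r(\Psi_{\tilde\beta} A)
  \ll \frac{d_r^{1/2} |\beta - \tilde\beta|}{|\Delta(A)|}.
\end{equation}
\end{lemma}
\begin{proof}
We use Moser's construction \cite{Mo}. Let $u$ be the class function of mean
zero with $\operatorname{div} \nabla u = -\beta$. Its $C^j$ norms are
$\ll |\beta|$. Let $\Psi_\beta$ be the flow, from $\tau = 0$ to $\tau = 1$, of
the vector field $v_\tau := \nabla u/(1+\tau\beta)$. Since
\[
  \partial_\tau (1+\tau\beta) + \operatorname{div}\bigl((1+\tau\beta) v_\tau\bigr) = 0,
\]
the map $\Psi_\beta$ pushes $dA$ forward to $(1+\beta)\,dA$. The first part of
\eqref{eq:mean} follows by orthogonality of characters. The second follows
from Gronwall's inequality.

At a regular point of the diagonal torus, the gradient of a class function is
tangent to the torus. In angular coordinates on the torus,
\[
  \nabla \log|\Delta| = \tfrac12 \sum_{\alpha > 0} \cot(\alpha/2) \nabla\alpha,
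\]
where $\alpha$ runs over the positive roots. By Weyl invariance,
$\langle \nabla u, \nabla\alpha \rangle$ vanishes on the wall
$e^{i\alpha} = 1$, so it is $\ll |\sin(\alpha/2)|$. Thus $\log|\Delta|$ has
bounded derivative along the flow, and
\begin{equation}\label{eq:Delta}
  |\Delta(\Psi_\beta A)| \asymp |\Delta(A)|.
\end{equation}

By Weyl's character formula, $\theta_r = N/\Delta$, where $N$ is a signed sum
of $n!$ exponentials of frequency $\ll h_r$ that vanishes on every wall. Hence
$N \ll 1$, $\nabla N \ll h_r$ and $N \ll h_r \min_\alpha |\sin(\alpha/2)|$. It
follows that $\theta_r \ll |\Delta|^{-1}$ and
$\nabla\theta_r \ll h_r |\Delta|^{-1}$. The first bound in \eqref{eq:lip} now
follows from \eqref{eq:Delta}. For the second, integrate $\nabla\theta_r$
along the path $x \mapsto \Psi_{(1-x)\beta + x\tilde\beta} A$ and use
\eqref{eq:h}, \eqref{eq:mean} and \eqref{eq:Delta}.
\end{proof}

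\subsection{A random starting point}\label{sec:random}
Call a sequence $(\beta(p))_p$ of such class functions \emph{admissible} if
\begin{equation}\label{eq:admissible}
  \beta_r(p) = \sum_\psi \bar\psi(p) \int_{\mathbb{R}} b_{r,\psi}(y) p^{iy} \, dy
  \quad \text{with} \quad
  \sum_{r,\psi} 3^{d_r} \int_{\mathbb{R}} \ell(q_\psi,y) |b_{r,\psi}(y)| \, dy \leq \rho,
\end{equation}
where $\psi$ runs over the primitive characters. Then $|\beta(p)| \leq \rho$.
By the Riemann--Lebesgue lemma and dominated convergence,
$|\beta(p)| \to 0$ as $p \to \infty$.

\begin{lemma}\label{lem:random}
Let the $A_p^0$ be independent and Haar distributed in $\SU(n)$. Almost surely
there is a constant $C$ with the following property. For every admissible
sequence and all $r$ and $\chi$, the series
\[
  N(s) := \sum_p \chi(p) p^{-s} \bigl(\theta_r(\Psi_{\beta(p)} A_p^0) - \beta_r(p)\bigr)
\]
extends holomorphically to $\sigma > 0.85$, and
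$|N(s)| \leq C d\, \ell(q,t)^{1/2}$ for $0.85 < \sigma < 2$.
\end{lemma}

The proof is in Appendix \ref{sec:random-proof}. The uniformity in $\beta$
matters, because our eventual choice of $\beta$ depends on $(A_p^0)$. We now
fix one sequence $(A_p^0)$ that has this property and is equidistributed.

\subsection{The unknown}\label{sec:unknown}
Let $\mathcal{S}$ be the strip $1 \leq \sigma \leq 1.1$. For $f$ continuous on
$\mathcal{S}$ and holomorphic in its interior, and for $m \in \mathbb{Z}$, put
\[
  [f]_m := \sup |f| + \sup |f'|,
\]
with both suprema taken over the interior points with $|t-m| < 1$. Note that
$[fg]_m \leq [f]_m [g]_m$.

Our unknown is a family $c = (c_\iota)$ of such functions satisfying
\begin{equation}\label{eq:ball}
  c_{\bar\iota}(s) = \overline{c_\iota(\bar s)},
  \qquad
  \sum_{\iota,m} 3^{d} \ell(q,m) [c_\iota]_m \leq \rho.
\end{equation}
We attach to it the numbers
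\begin{equation}\label{eq:beta}
  \beta_r(p) := \frac{\log p}{2\pi} \sum_\psi \bar\psi(p)
  \int_{\mathbb{R}} c_{r,\psi}(1+iy) p^{iy} \, dy.
\end{equation}
The symmetry in \eqref{eq:ball} gives
$\beta_{\bar r}(p) = \overline{\beta_r(p)}$, so $\beta(p)$ is real-valued. The
function $y \mapsto c_{r,\psi}(1+iy)$ is Lipschitz, with constant at most
$[c_{r,\psi}]_m$ on $|y-m| < 1$. Integration by parts therefore gives
\eqref{eq:admissible}, with
\[
  b_{r,\psi}(y) = -\tfrac{1}{2\pi} c_{r,\psi}'(1+iy).
\]
We define
\[
  A_p := \Psi_{\beta(p)} A_p^0,
\]
and write $L_\iota(s) = L(s, r \otimes \chi)$ for the resulting Euler
products. Since $|\beta(p)| \to 0$, the sequence $(A_p)$ is equidistributed.
For $1 < \sigma \leq 1.1$, define $R_\iota$ and $W_\iota$ by
\[
  \log L_\iota = c_\iota + R_\iota, \qquad W_\iota := e^{R_\iota}.
\]
Proposition \ref{prop:R} below continues these functions to
$0.89 \leq \sigma \leq 1.1$, where $W_\iota$ grows at most polynomially in
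$t$.

\subsection{A solution of the functional equation}
For $v \in \{0.9, 1.1\}$ and $-1 < \sigma \leq 2$ with $\sigma \neq v$, put
\[
  I_v(s) := \frac{1}{2\pi i} \int_{(v)} \frac{W(w)}{G(w)}
  \bigl(q(\kappa+s)\bigr)^{\nu(w-s)/2} e^{d(w-s)^2} \frac{dw}{w-s},
\]
using the principal branch of the power. Define the truncation and the tail of
$W$ by
\[
  F := G I_{1.1} \quad (-1 < \sigma < 1.1), \qquad T := I_{0.9}.
\]
Then $F$ is holomorphic, and a contour shift gives
\begin{equation}\label{eq:F}
  F = W + GT \quad (0.9 < \sigma < 1.1), \qquad
  F = GT \quad (-1 < \sigma < 0.9).
\end{equation}
To adjust the central value, put
\[
  y_\iota := z_\iota - F(\tfrac12) - \eps(\chi)^d \overline{F(\tfrac12)}.
\]
By \eqref{eq:sym}, we have $y_\iota = \eps(\chi)^d \overline{y_\iota}$. Now
consider
\[
  M := F + X F^* + y_\iota B.
\]
It satisfies $M(\tfrac12) = z_\iota$. Its completion is
\begin{equation}\label{eq:M}
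  \gamma M = \gamma F + \eps(\chi)^d (\gamma F)^*
  + y_\iota \gamma(\tfrac12) e^{d(s-1/2)^2}.
\end{equation}
This is holomorphic for $-0.1 < \sigma < 1.1$ and satisfies
$\gamma M = \eps(\chi)^d (\gamma M)^*$. It is bounded for
$-0.05 \leq \sigma \leq 1.05$, since there $I_{1.1}$ grows polynomially in $t$
while $\gamma G$ decays exponentially.

Suppose that $L = M$ for $1 < \sigma < 1.1$. Then $\Lambda = \gamma L$
continues to $\sigma > -0.1$ by \eqref{eq:M}, and to the whole plane by the
functional equation. It is bounded in vertical strips because $L$ is bounded
for $\sigma \geq 1.05$. So the conclusions of Theorem \ref{thm:main} hold for
this $\iota$.

By \eqref{eq:F}, we have $M = W + H$ for $1 < \sigma < 1.1$, where
\begin{equation}\label{eq:H}
  H := GT + X G^* T^* + y_\iota B.
\end{equation}
The function $H$ is holomorphic near $\mathcal{S}$. Since $L = W e^c$, it
remains to find a family $c$ satisfying \eqref{eq:ball} and
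\begin{equation}\label{eq:fixed}
  c_\iota = \log(1 + H_\iota/W_\iota) \quad \text{for every } \iota.
\end{equation}

\subsection{Main estimates}
The following are proved in \S\ref{sec:R} and \S\ref{sec:H}. Both hold
uniformly for all $c$ satisfying \eqref{eq:ball}.

\begin{proposition}\label{prop:R}
The function $R_\iota$ extends to a continuous function on
$0.89 \leq \sigma \leq 1.1$, holomorphic in the interior. In that strip
$R_\iota(s) \ll d\,\ell(q,t)^{9/10}$. Moreover,
$[R_\iota]_m \ll d\,\ell(q,m)^{9/10}$.
\end{proposition}

\begin{proposition}\label{prop:H}
We have $[H_\iota]_m \prec \mathcal{H}_{\iota,m}$, where
\[
  \mathcal{H}_{\iota,m} := Q(m)^{-0.048\nu}
  + |z_\iota| q^{-d/4} \kappa^{-\nu/5} \ell(q,m) e^{-dm^2/3}.
\]
\end{proposition}

\subsection{The fixed point}
Proposition \ref{prop:R} gives
$[1/W]_m \leq \exp([R]_m) \prec E(q,m) \ell(q,m)^{-2}$. By Proposition
\ref{prop:H}, there is therefore a fixed $C_0$ such that
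\[
  [H_\iota/W_\iota]_m \leq \tfrac12 \eta_{\iota,m},
  \qquad
  \eta_{\iota,m} := C_0^{d} E(q,m) \ell(q,m)^{-2} \mathcal{H}_{\iota,m}.
\]
The numbers $\eta_{\iota,m}$ do not depend on $c$. We claim that, for $\kappa$
sufficiently large,
\begin{equation}\label{eq:eta}
  \sum_{\iota,m} 3^d \ell(q,m) \eta_{\iota,m} \leq \rho.
\end{equation}

By \eqref{eq:E} and \eqref{eq:nu}, we have $E(q,m) \prec Q(m)^{0.001\nu}$ and
\[
  Q(m)^{-0.047\nu} \leq \kappa^{-0.002\nu} \bigl(q(1+|m|)\bigr)^{-9/4}.
\]
There are at most $q$ characters of conductor $q$. So for each $r$, the first
term of $\mathcal{H}_{\iota,m}$ contributes $\prec \kappa^{-0.002\nu}$ to
\eqref{eq:eta}. By the second estimate in \eqref{eq:E}, for each $\iota$ the
second term contributes
\[
  \prec \kappa^{-\nu/5} |z_\iota| q^{-d/4} \exp\bigl(d(\log q)^{19/20}\bigr).
\]
Since $\nu \geq d/(2n^2)$, the powers of $\kappa$ absorb the implied factors
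$C^d$. By \eqref{eq:summable} and the count of representations in
\S\ref{sec:reps}, the total tends to zero as $\kappa \to \infty$. This proves
\eqref{eq:eta}.

Choose such a $\kappa$. Let $\mathcal{K}$ be the set of families $c$ that have
the symmetry in \eqref{eq:ball} and satisfy $[c_\iota]_m \leq \eta_{\iota,m}$
for all $\iota$ and $m$. Give it the topology of locally uniform convergence
on $\mathcal{S}$ in each component. It is a nonempty convex subset of a real
Fr\'echet space, and it is compact by the Arzel\`a--Ascoli theorem. By
\eqref{eq:eta}, its members satisfy \eqref{eq:ball}, and each
$\eta_{\iota,m} \leq 1$. The power series of the logarithm thus defines
\[
  \Phi(c) := \bigl(\log(1 + H_\iota/W_\iota)\bigr)_\iota,
  \qquad \text{with} \quad [\Phi(c)_\iota]_m \leq \eta_{\iota,m}.
\]
Every step of the construction respects the symmetry in \eqref{eq:ball}, by
\eqref{eq:sym} and the identity $\eps(\bar\chi) = \overline{\eps(\chi)}$.
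Hence $\Phi$ maps $\mathcal{K}$ into itself.

To see that $\Phi$ is continuous, let $c^{(j)} \to c$ in $\mathcal{K}$.
Dominated convergence in \eqref{eq:beta} gives
$|\beta^{(j)}(p) - \beta(p)| \to 0$, so $A_p^{(j)} \to A_p$ for each $p$. Thus
$R^{(j)}_\iota \to R_\iota$ pointwise for $1 < \sigma < 1.1$. By Proposition
\ref{prop:R} and Vitali's theorem, the same holds for $0.89 < \sigma < 1.1$.
By \eqref{eq:F} and \eqref{eq:H}, the function $H_\iota$ depends on $c$ only
through the integral $T$ over the line of real part $0.9$. So
$H^{(j)}_\iota \to H_\iota$ pointwise, again by dominated convergence.
Therefore $\Phi(c^{(j)}) \to \Phi(c)$ pointwise in the interior of
$\mathcal{S}$, and hence in $\mathcal{K}$, by compactness.

The Schauder--Tychonoff theorem provides a fixed point of $\Phi$. This solves
\eqref{eq:fixed}, so Theorem \ref{thm:main} follows from Lemma
\ref{lem:random} and Propositions \ref{prop:R} and \ref{prop:H}.

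\section{Estimates for $R$}\label{sec:R}
In this section we prove Proposition \ref{prop:R}. Call a function
\emph{acceptable} if it is continuous for $0.89 \leq \sigma \leq 3/2$,
holomorphic in the interior, and $\ll d\,\ell(q,t)^{9/10}$. By Cauchy's
estimate, an acceptable function satisfies both bounds of the proposition.

\subsection{Removing the random part}
For $\sigma > 1$ we have
\[
  \log L_\iota(s) = \sum_p \frac{\chi(p)\beta_r(p)}{p^s} + N(s)
  + \sum_p \sum_{k \geq 2} \frac{\chi(p)^k \theta_r(A_p^k)}{k p^{ks}}.
\]
The function $N$ is acceptable by Lemma \ref{lem:random}. The last sum
converges absolutely and is $\ll d$ for $\sigma \geq 0.89$, so it is
acceptable too.

\subsection{Orthogonality}
Insert \eqref{eq:admissible} into the first sum, and apply Lemma
\ref{lem:primes} to the character $\chi\bar\psi$ modulo $q q_\psi$. Since
$\chi$ and $\psi$ are primitive, this character is principal exactly when
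$\psi = \chi$. We obtain
\[
  \sum_p \frac{\chi(p)\beta_r(p)}{p^s}
  = J(s) + \sum_\psi \int_{\mathbb{R}} b_{r,\psi}(y) P(s-iy, \chi\bar\psi) \, dy,
\]
where
\[
  J(s) := -\frac{1}{2\pi i} \int_{(1)} c_\iota'(w) \log\frac{s-w+1}{s-w} \, dw.
\]
For $\sigma \geq 0.89$, Lemma \ref{lem:primes} and \eqref{eq:ell} give
\[
  P(s-iy,\chi\bar\psi) \ll \ell(q,t)^{9/10} \ell(q_\psi,y).
\]
By \eqref{eq:admissible}, the sum over $\psi$ is therefore acceptable.

\subsection{The diagonal term}
It remains to treat $J - c_\iota$. Integration by parts gives
\begin{equation}\label{eq:J1}
  J(s) = \frac{1}{2\pi i} \int_{(1)} \frac{c_\iota(w) \, dw}{(s-w)(s-w+1)}
  \qquad (\sigma > 1).
\end{equation}
For $1 < \sigma < 1.1$, we move the contour past the pole at $w = s$ and find
\begin{equation}\label{eq:J2}
  J(s) - c_\iota(s) = \frac{1}{2\pi i} \int_{(1.1)} \frac{c_\iota(w) \, dw}{(s-w)(s-w+1)}.
\end{equation}
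The right side is holomorphic for $0.1 < \sigma < 1.1$, and so provides the
required continuation.

By \eqref{eq:ball}, both $c_\iota$ and $c_\iota'$ are bounded by $\rho$. Hence
$J - c_\iota$ and its derivative are $\ll 1$. For
$0.89 \leq \sigma \leq 1.05$ this follows from \eqref{eq:J2}, and on the rest
of the strip it follows from \eqref{eq:J1}. This proves Proposition
\ref{prop:R}.

\section{Estimates for $H$}\label{sec:H}
In this section we prove Proposition \ref{prop:H}.

\subsection{The basic integral}
Write $w = 0.9 + i(t+x)$. By Proposition \ref{prop:R}, \eqref{eq:E} and
\eqref{eq:nu},
\[
  W(w)/G(w) \prec E(q,t+x) \prec Q(t)^{0.001\nu} (1+|x|)^d.
\]
For $-\tfrac12 \leq \sigma \leq 2$ we have $|\kappa+s| \asymp \kappa + |t|$
and $|\arg(\kappa+s)| \leq \pi/2$. Thus
\[
  \bigl(q(\kappa+s)\bigr)^{\nu(w-s)/2} e^{d(w-s)^2}
  \prec Q(t)^{\nu(0.9-\sigma)/2} e^{d(|x| - x^2)}.
\]
Integrating over $x$, we obtain
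\begin{equation}\label{eq:T}
  T(s) \prec Q(t)^{\nu(0.451 - \sigma/2)}
  \qquad (-\tfrac12 \leq \sigma \leq 2, \ |\sigma - 0.9| \geq 0.05).
\end{equation}

\subsection{The tail and the dual term}
Let $0.999 \leq \sigma \leq 1.2$. Since $|G| \leq 1$, the estimate
\eqref{eq:T} holds for $GT$. Applying \eqref{eq:T} at $1 - \bar s$ and using
\eqref{eq:X}, we get the same estimate for the dual term:
\[
  X G^* T^* \prec Q(t)^{-\nu(\sigma - 1/2) + \nu(0.451 - (1-\sigma)/2)}
  = Q(t)^{\nu(0.451 - \sigma/2)}.
\]
Here $0.451 - \sigma/2 < -0.048$. Cauchy's estimate on discs of radius $0.001$
now yields
\[
  [GT]_m + [X G^* T^*]_m \prec Q(m)^{-0.048\nu}.
\]

\subsection{The central value}
By \eqref{eq:F} and \eqref{eq:T}, we have
$F(\tfrac12) \prec (q\kappa)^{0.201\nu}$. So \eqref{eq:B} gives
\[
  [y_\iota B]_m \prec \bigl(|z_\iota| + (q\kappa)^{0.201\nu}\bigr)
  q^{-d/4} \kappa^{-\nu/4} \log(q\kappa)\, e^{-dm^2/3}.
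\]
Since $\kappa^{-\nu/4}\log(q\kappa) \ll \kappa^{-\nu/5}\ell(q,m)$, the part
involving $z_\iota$ is $\prec$ the second term of $\mathcal{H}_{\iota,m}$.
Since $d \geq \nu$ and $Q(m) \leq q\kappa(1+|m|)$, the other part is
\[
  \prec (q\kappa)^{-0.048\nu} e^{-dm^2/3} \prec Q(m)^{-0.048\nu}.
\]
In view of \eqref{eq:H}, this proves Proposition \ref{prop:H}.

\appendix

\section{Random sums over primes}\label{sec:random-proof}
We prove Lemma \ref{lem:random}. We use Gaussian symmetrization, the
Sudakov--Fernique comparison inequality and the concentration of Gaussian
suprema, for all of which see \cite[Chapters 3, 4, 6]{LT}. The suprema below
may be restricted to countable dense sets, so they are measurable. Implied
constants in this appendix depend only on $n$. For a random variable $Y$, let
$\|Y\|$ denote the subgaussian norm, that is, the infimum of those $K > 0$ for
which $\E \exp(|Y|^2/K^2) \leq 2$.

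\begin{lemma}\label{lem:max}
Fix $\sigma_0 < \sigma_1 < 2$. Let $(Y_j)$ be a countable family of random
continuous nonnegative subharmonic functions on $\mathbb{C}$, with
$\|Y_j(s)\| \leq K$ for $\sigma \geq \sigma_0$. Let $a_j \geq 1$ satisfy
$\sum_j e^{-3a_j} \ll 1$. Then
\[
  \E \sup_j \sup_{\sigma_1 \leq \sigma \leq 2}
  \frac{Y_j(s)}{(a_j + \log(1+|t|))^{1/2}} \ll K.
\]
\end{lemma}
\begin{proof}
Let $Y_{j,m}$ be the supremum of $Y_j$ over the rectangle
$\sigma_1 \leq \sigma \leq 2$, $|t-m| \leq 1$. It is $\ll$ the average of
$Y_j$ over a slightly larger rectangle, so $\|Y_{j,m}\| \leq C K$ for some
fixed $C$. Therefore
\[
  U := \sum_{j,m} e^{-3a_j} (1+|m|)^{-2} \exp\bigl(Y_{j,m}^2/(CK)^2\bigr)
\]
has $\E U \ll 1$. The lemma follows from the inequality
\[
  Y_{j,m}^2 \leq (CK)^2 \bigl(3a_j + 2\log(1+|m|) + U\bigr). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:random}]
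Let $N_x$ be the part of $N$ with $p \leq x$. Put
\[
  Z_x := \sup \frac{|N_x(s)|}{d\,\ell(q,t)^{1/2}},
\]
where the supremum is over admissible $\beta$, over all $r$ and $\chi$, and
over $0.85 \leq \sigma \leq 2$. It suffices to show that $\E Z_x \ll 1$. For
then Fatou's lemma shows that, almost surely, $Z_x$ is bounded along some
sequence $x \to \infty$. Since $N_x \to N$ for $\sigma > 1$, Vitali's theorem
gives both the continuation and the bound.

By \eqref{eq:mean}, the summands of $N_x$ have mean zero. Let the $g_p$ be
independent standard Gaussian variables, independent of the $A_p^0$, and put
\[
  S_{\beta,\iota}(s) := d^{-1/2} \sum_{p \leq x} g_p \chi(p) p^{-s}
  \theta_r(\Psi_{\beta(p)} A_p^0),
  \qquad
  Y_\iota(s) := \sup_\beta |S_{\beta,\iota}(s)|.
\]
Symmetrization gives
\begin{equation}\label{eq:symmetrize}
  \E Z_x \ll \E \sup_\iota \sup_{0.85 \leq \sigma \leq 2}
  \frac{Y_\iota(s)}{(d\,\ell(q,t))^{1/2}}.
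\end{equation}
Put $w_p := |\Delta(A_p^0)|^{-1}$ and $K^2 := \sum_p w_p^2 p^{-4/3}$. By
\eqref{eq:Weyl}, we have $\E K \ll 1$. We now condition on the $A_p^0$ and
show that the right side of \eqref{eq:symmetrize} is $\ll K$.

First apply Lemma \ref{lem:max} to the functions
$|\sum_{p \leq x} g_p w_p \bar\psi(p) p^{-s}|$, with $\sigma_0 = 2/3$,
$\sigma_1 = 3/4$ and $a_\psi = \log(10 q_\psi)$. This gives
\begin{equation}\label{eq:linear}
  \E \sup_{\psi,y} \frac{1}{\ell(q_\psi,y)}
  \Bigl|\sum_{p \leq x} g_p w_p \bar\psi(p) p^{-3/4+iy}\Bigr| \ll K.
\end{equation}

Next choose $\iota$, and $s$ with $\sigma \geq 3/4$. Take further independent
standard Gaussians $g_{p,r'}$ and $\tilde g_{p,r'}$, and define
\[
  S'_\beta := \Re \sum_{r'} 2^{d_{r'}} \sum_{p \leq x}
  (g_{p,r'} + i \tilde g_{p,r'}) w_p p^{-3/4} \beta_{r'}(p).
\]
By \eqref{eq:lip}, we have $\E|S_{\beta,\iota}(s)|^2 \ll K^2$ and
\[
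  \E |S_{\beta,\iota}(s) - S_{\tilde\beta,\iota}(s)|^2
  \ll \sum_{p \leq x} w_p^2 p^{-3/2} |\beta(p) - \tilde\beta(p)|^2
  = \E |S'_\beta - S'_{\tilde\beta}|^2.
\]
By \eqref{eq:admissible} and \eqref{eq:linear},
\[
  \E \sup_\beta S'_\beta \ll \sum_{r'} (2/3)^{d_{r'}} K \ll K.
\]
The Sudakov--Fernique inequality, applied to the real and imaginary parts of
$S_{\beta,\iota}(s)$, gives $\E Y_\iota(s) \ll K$. Gaussian concentration then
gives $\|Y_\iota(s)\| \ll K$.

Finally, $Y_\iota$ is continuous and subharmonic, being the supremum of the
moduli of a locally bounded family of entire functions. Apply Lemma
\ref{lem:max} to it with $\sigma_0 = 3/4$, $\sigma_1 = 0.85$ and
$a_\iota = d + \log(10q)$. Since $d + \ell(q,t) \leq d\,\ell(q,t)$, this gives
the required bound.
\end{proof}

\section{Comparison with the approach of Holowinsky and Nelson}\label{sec:comparison}

\subsection{Their inputs}
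Let $(A_p)$ be given by Theorem \ref{thm:main}. Define multiplicative
coefficients $\lambda(m_1,\dots,m_{n-1})$ by evaluating Schur polynomials at
the $A_p$, as for a cusp form. The argument of \cite{HN} uses three kinds of
information about $\pi$, and each has its rank $n$ analogue here.
\begin{enumerate}
\item The Hecke relations hold by definition. The Rankin--Selberg upper bounds
  hold in the stronger form
  $\lambda(m_1,\dots,m_{n-1}) \ll_\epsilon (m_1 \cdots m_{n-1})^\epsilon$,
  since the $A_p$ are unitary.
\item The approximate functional equation follows from \eqref{eq:nice}.
\item K{\i}ral and Zhou \cite{KZ} derive the Voronoi formula, for every
  modulus, from the Hecke relations and the functional equations of the
  primitive Dirichlet twists. Their derivation does not use automorphy.
\end{enumerate}
In addition, the Rankin--Selberg convolution $\zeta(s) L(s,\mathrm{Ad})$ and
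its twists have the usual continuation and functional equations. By
equidistribution, $|\tr A_p|^2$ has mean value $1$, so the lower bounds needed
for amplification are available too.

Part (i) of the corollary shows that no argument resting on these facts alone
can prove \eqref{eq:subconvex} for $n \geq 100$. This remains true if
$\delta$ is allowed to depend on $\pi$.

\subsection{Failure of automorphy}
Suppose that $A_p$ is, for all but finitely many $p$, the Satake parameter of
an automorphic representation of $\GL_n$ over $\mathbb{Q}$. The $A_p$ are
unitary and $|\tr A_p|^2$ has mean value $1$, so this representation is
cuspidal by Rankin--Selberg theory \cite{JS}. Its central character is
trivial, and there are only countably many such representations.

For each of them, the probability is zero that the distance from $A_p^0$ to
its Satake class at $p$ tends to zero. On the other hand,
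$\operatorname{dist}(A_p,A_p^0) \to 0$. So after discarding a null set in
\S\ref{sec:random}, none of our sequences is automorphic. In particular, the
conjecture of \cite{CPS} that twists by characters suffice in the converse
theorem does not hold in these ranks.

\subsection{What is not covered}
We say nothing about twists by cusp forms on $\GL_m$ with $m \geq 2$. The
functional equations for $m = 2$ occur in Munshi's original proof \cite{Mu},
although \cite{HN} shows that they can be avoided when $n=3$.

We have not tried to minimize $n$. A heuristic count suggests the true
threshold. The functional equations constrain the coefficients of size about
$x$ through the pairs $(\chi,t)$ with $(q(1+|t|))^{n/2} \leq x$. These amount
to roughly $x^{4/n}$ conditions, and about $x/\log x$ primes are available to
meet them. We therefore expect Theorem \ref{thm:main} to hold for every
$n \geq 5$, but we have not proved this.

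\end{document}
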